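# Localisation and the free-field limit for gradient models with arbitrary even potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbour gradient model on $\mathbb Z^d$, $d\ge2$, at any temperature. The even potential is subject only to mild growth and continuity conditions: it need not be convex, monotone, smooth or finite. We construct an ergodic zero-tilt gradient Gibbs measure of minimal free energy that is localised for $d\ge3$, has the covariance asymptotics of the Gaussian free field, and converges to that field under rescaling. Double-well potentials and the hammock potential are covered. The proof has two independent parts. First, every ergodic gradient field of finite variance that is reflection positive in all coordinate and diagonal hyperplanes through sites has these properties. Second, every such model has a free-energy minimiser with this reflection positivity. As a corollary, proper 3-colourings of $\mathbb Z^d$ have several measures of maximal entropy for every $d\ge3$.

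## 1. Introduction

### 1.1 The problem and previous results

The gradient model gives heights $\varphi:\mathbb Z^d\to\mathbb R$ (or $\mathbb Z$) the formal weight $\prod_{x\sim y}w(\varphi(x)-\varphi(y))$, where $w=e^{-\beta V}$ is even. Brascamp, Lieb and Lebowitz [BLL] conjectured that the heights are localised for $d\ge3$ for essentially every $V$; see also [V, Open Problem 1]. It is further conjectured that the scaling limit is always a multiple of the Gaussian free field (GFF). The best results known to me are the following.

* **Uniformly convex $V$.** Localisation is proved in [BLL], the scaling limit in [NS, GOS], and covariance decay in [DD].
* **Perturbative non-convex regimes.** High temperature is treated in [CD] and low temperature in [ABKM]. In the latter regime Hilger [H] proved that gradient covariances agree with those of the GFF to leading order.
* **Localisation beyond uniform convexity.** Classes of degenerate convex potentials are treated in [MaP, D]. Sellke [Se] covers $V'(s)\ge\min(\varepsilon s,(1+\varepsilon)/s)$ for $s>0$. For integer Lipschitz functions and homomorphisms, localisation is known in high dimension [P].
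* **Scaling limits beyond uniform convexity.** Gaussian mixtures are treated in [BS], and $V(s)=|s|$ in [AW]. Buchholz, Cotar and Schweiger [BCS] cover $V'(s)\ge\alpha s$ for $s>0$, with $V''$ bounded.
* **Particular planar models.** GFF limits are known for the high-temperature discrete Gaussian model [BPR], the six-vertex model in a range of parameters [DKLM], and Lipschitz surfaces on the triangular lattice [O].

These results cover neither the double well at general temperature (see [B, §6.3]) nor the hammock potential $w=\frac12\mathbf 1_{[-1,1]}$ in $d\ge3$.

### 1.2 Results

Heights are real or integer, and integrals over heights use Lebesgue or counting measure accordingly. We assume:

**(W)** The function $w\ge0$ is even and bounded, $\int w=1$, and $\int|s|^nw(s)\,ds<\infty$ for all $n$. For real heights, $w$ is continuous almost everywhere.

After normalisation, (W) holds at every $\beta>0$ for each continuous even $V$ with $V(s)/\log|s|\to\infty$. It also holds for the hammock.

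A *gradient measure* is a law of $\varphi$ modulo constants. We write $\eta_i(x)=\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$, and $\eta_e$ for the gradient along an edge $e$. If $\sum f=0$, put $\varphi(f)=\sum f(x)\varphi(x)$ and $\hat f(k)=\sum f(x)e^{ik\cdot x}$. Momentum integrals carry a factor $(2\pi)^{-1}$ per dimension, and $\boldsymbol\pi=(\pi,\dots,\pi)$. A *minimiser* is a translation-invariant gradient measure of minimal specific free energy (§4.1).

**Theorem 1.** Let $d\ge2$ and assume (W). There is an ergodic gradient Gibbs measure $\mu$ of zero tilt, which is a minimiser and has $\sigma^2:=\mathbb E\eta_1(0)^2<\infty$, and there is a constant $\kappa\ge0$, such that the following hold. For real heights, $\kappa>0$.

**(a) Infrared bound.** There are $b\ge0$ and a function $S$, smooth off $\{0,\boldsymbol\pi\}$, such that
$$\mathbb E|\varphi(f)|^2=\int|\hat f|^2S\,dk+b|\hat f(\boldsymbol\pi)|^2$$
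for all finitely supported $f$ of sum zero. Moreover
$$S(k)\le C_d\,\sigma^2\operatorname{dist}(k,\{0,\boldsymbol\pi\})^{-2},\qquad \lim_{k\to0}|k|^2S(k)=\kappa .$$

**(b) Height fluctuations.** If $d\ge3$, then $\sup_x\mathbb E(\varphi(x)-\varphi(0))^2\le C_d\sigma^2$. If $d=2$, then $\mathbb E(\varphi(x)-\varphi(0))^2=(\kappa/\pi+o(1))\log|x|$.

**(c) Covariances.** Let $\varphi^\square(x)=2^{-d}\sum_{v\in\{0,1\}^d}\varphi(x+v)$, and let $G_0$ be the Green function of $-\Delta$ on $\mathbb R^d$. Then
$$\operatorname{Cov}(\nabla_i\varphi^\square(0),\nabla_j\varphi^\square(x))=-\kappa\,\partial_i\partial_jG_0(x)+o(|x|^{-d}).$$

**(d) GFF limit.** For $u\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, the variable
$$\eta_N(u)=N^{-d/2}\sum_{x,i}u_i(x/N)\eta_i(x)$$
converges in law to a centred Gaussian of variance $\kappa\int|k\cdot\hat u(k)|^2|k|^{-2}dk$. The variances converge too.

Theorem 1 follows from two more general statements. A *root* is a vector $\pm e_i$ or $\pm e_i\pm e_j$ with $i\ne j$. A *wall* is a hyperplane $H=\{\alpha\cdot x=n\}$, with $\alpha$ a root and $n\in\mathbb Z$. We write $H^\pm$ for its closed half-spaces and $\theta=\theta_H$ for its reflection. The reflection preserves $\mathbb Z^d$, and no edge joins the two open half-spaces.

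Let $\mathcal F_A$ be the $\sigma$-field generated by height differences within $A$. A translation-invariant gradient measure is **fully reflection positive (FRP)** if, for every wall, it is $\theta$-invariant and $\mathbb E[F\,\theta F]\ge0$ for all bounded real $\mathcal F_{H^+}$-measurable $F$.

**Theorem 2.** In dimension $d\ge2$, every ergodic FRP gradient measure with $\sigma^2<\infty$ satisfies (a)–(d) for some $\kappa\ge0$. No Gibbs property is needed.

**Theorem 3.** Assume (W).

1. Every minimiser is a gradient Gibbs measure under which $\eta$ has all moments.
2. An ergodic FRP minimiser exists.
3. For real heights, every ergodic FRP minimiser has $\kappa>0$.
4. Every minimiser is FRP, unless there are periodic minimisers whose smallest periods are arbitrarily large.

Here a *periodic minimiser* is a $q\mathbb Z^d$-invariant measure whose average over translations is a minimiser.

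**Corollary 4.** Let $d\ge3$. Under (W) there is a translation-invariant Gibbs measure for the heights themselves, with finite variance. Proper 3-colourings of $\mathbb Z^d$ have at least three ergodic measures of maximal entropy.

Phase coexistence for 3-colourings was previously known for large $d$ [P, GKRS].

**Scope.** The results concern infinite-volume measures of zero tilt. They give no convergence rate, unlike [H], and no finite-volume bounds, unlike [MaP, D, Se]. For convex $V$ and real heights, the ergodic minimiser of zero tilt is unique [Sh, Ch. 8], so Theorem 1 concerns that measure. For non-convex $V$ uniqueness can fail [BK2]. We then treat all ergodic FRP minimisers, but we do not exclude the exceptional case in Theorem 3(4). For integer heights, $\kappa$ may vanish. The averaging in (c) removes the staggered mode $\boldsymbol\pi$, which FRP allows to carry long-range order.

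### 1.3 Method and credit

The classical infrared bound [FSS] uses reflections through edges, which requires $w$ to be positive definite. Reflections through sites require nothing of $w$, and we show that they suffice if the diagonal ones are also available. Periodic boundary conditions do not supply both families at once. We therefore construct FRP states variationally, by folding minimisers along walls.

Spectral representations in coordinate and diagonal directions are classical; see [AD]. Qiu [Q] recently used such reflections to obtain rotational invariance of two-point functions in spin models, verifying the positivity model by model. Lemma 7 is a statement of that type, and its proof uses the Malgrange–Zerner flat-tube idea. Reflection positivity is also central to [DKLM, O]. Lemma 8 is modelled on Kipnis–Varadhan [KV]. Folding is in the spirit of the reflection arguments of [CL]. Section 5 adapts ideas from [BK1] and [MiP].

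## 2. The two-point function

**Lemma 5.** Let $\mu$ be FRP, and let $F$ be invariant under the translation $\tau_v$. For every wall not parallel to $v$, the function $F$ is almost surely $\mathcal F_{H^+}$-measurable and $\theta F=F$. In particular, a function invariant under $\tau_{\ell e_1}$, $\ell\ge1$, is invariant under all translations with even coordinate sum.

*Proof.* We may take $F$ bounded and real. Approximate $F$ by local functions and translate them by $\pm nv$. This shows that $F$ is measurable with respect to each half-space, and hence so is $\theta F$. Reflection positivity applied to $F-\theta F$ gives $-\mathbb E(F-\theta F)^2\ge0$. For the last claim, reflections in adjacent parallel walls generate the translations by $2e_1$ and $e_1\pm e_j$. ∎

In the rest of §§2–3, $\mu$ is as in Theorem 2. Reflection invariance gives $\mathbb E\eta=0$, so by ergodicity the spectral measure of $\eta$ has no atom at $0$. Since $\eta$ is curl-free, there is a measure $\mathbf S$ on the punctured torus with
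$$\mathbb E|\varphi(f)|^2=\int|\hat f|^2d\mathbf S,\qquad \int\sum_i|e^{ik_i}-1|^2d\mathbf S=d\sigma^2\tag{1}$$
for all rapidly decaying $f$ of sum zero. We extend $\mathbf S$ periodically to $\mathbb R^d$, and put $\mathcal Z=\{0,\boldsymbol\pi\}+2\pi\mathbb Z^d$.

Let $\mathscr S$ be the class of functions on $\mathbb R\setminus\pi\mathbb Z$ of the form
$$s(t)=\int_{[-1,1]}\frac{\nu(d\lambda)}{|1-\lambda e^{it}|^2},$$
with $\nu$ a finite positive measure. The mass of $\nu$ is at most $2s(\pi/2)$, so $\mathscr S$ is closed under finite pointwise limits. The denominator equals $(1+\lambda^2)(1-a\cos t)$ with $|a|\le1$. It changes by at most half its value on a complex disc of radius $c|\sin t|$ about $t$. Hence
$$s(t)\le\frac{s(\pi/2)}{1-|\cos t|},\qquad |s^{(n)}(t)|\le C_n|\sin t|^{-n}s(t).\tag{2}$$

**Lemma 6.** Off $\mathcal Z$, the measure $\mathbf S$ has a smooth density $S$ with
$$|\partial^\gamma S(k)|\le C_{d,\gamma}\,\sigma^2\operatorname{dist}(k,\mathcal Z)^{-2-|\gamma|}.\tag{3}$$
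For every root $\alpha$ and every $p\perp\alpha$, the function $t\mapsto S(p+t\alpha)$ belongs to $\mathscr S$.

*Proof. Step 1: one root.* Write $k=p+t\alpha$ with $p\perp\alpha$. Let $\mathcal L$ be the projection of $2\pi\mathbb Z^d$ onto $\alpha^\perp$. Take a real $\chi\in C_c^\infty(\alpha^\perp\setminus\mathcal L)$ whose support has disjoint $\mathcal L$-translates, and a real polynomial $Q$.

Let $\hat f$ be the periodic function that equals $\chi(p)Q(e^{it})$ on $\operatorname{supp}\chi+\mathbb R\alpha$ and vanishes off the translates of this tube. Then $f$ decays rapidly, has sum zero, and is supported in $\{\alpha\cdot x\ge0\}$. Reflection positivity for $\varphi(f)$ gives
$$\int Q(e^{it})^2\,m(dt)\ge0,\qquad m(dt):=\int\chi(p)^2\,\mathbf S(dp,dt).$$
Here $m$ is a finite even measure on the circle. Its Fourier coefficients $c_n$ are bounded, and the matrix $(c_{n+n'})_{n,n'\ge0}$ is positive semidefinite. By Hamburger's theorem, $c_n=\int_{[-1,1]}\lambda^{|n|}\rho(d\lambda)$ for some $\rho\ge0$.

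Summing the Poisson kernel shows that, off $\pi\mathbb Z$, the measure $m$ has a density in $\mathscr S$. Products $\chi(p)^2\zeta(t)$ with $\zeta\ge0$ include mollifiers. So (2) gives the inequality of distributions
$$\pm\partial_\alpha^n\mathbf S\le C_n|\sin t|^{-n}\,\mathbf S\quad\text{on }\{p\notin\mathcal L,\ t\notin\pi\mathbb Z\}.\tag{4}$$

*Step 2: smoothness.* Fix $i\ne j$. If $k_i,k_j\notin\pi\mathbb Z$, then (4) applies at $k$ to $e_i$ and $e_j$. If $k_i\pm k_j\notin2\pi\mathbb Z$, it applies to $e_i\pm e_j$. Both conditions fail only when $(k_i,k_j)\equiv(0,0)$ or $(\pi,\pi)$ modulo $2\pi$. If $k\notin\mathcal Z$, every $i$ has a partner $j$ for which this does not happen. So (4) applies near $k$ to $d$ linearly independent roots.

Multiply $\mathbf S$ by a cutoff near $k$. All its pure derivatives in these $d$ directions are then finite measures, so its Fourier transform decays faster than any power. Thus $\mathbf S$ has a smooth density near $k$, with derivatives bounded in terms of its local mass. By (1) and compactness, (3) holds outside any fixed neighbourhood of $\mathcal Z$.

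The points $p+t\alpha$ with $t\notin\pi\mathbb Z$ avoid $\mathcal Z$. Letting $\chi^2$ concentrate, and using continuity in $p$, proves the last assertion of the lemma.

*Step 3: near $\mathcal Z$.* Let $k=k_0+q$, with $k_0\in\mathcal Z$ and $r=|q|$ small. Assume that $|q_1|$ is the largest coordinate. By (2),
$$S(k)\le Cr^{-2}S(\pi/2,k_2,\dots,k_d)\le C\sigma^2r^{-2}.$$
Take the roots $e_1$ and $e_1\pm e_j$, $j\ge2$, with the sign of $q_1q_j$. For each of them $|\sin t|\ge cr$ on a ball of radius $cr$ about $k$. Hence $|\partial_\alpha^nS|\le C_n\sigma^2r^{-2-n}$ on that ball. Rescaling the ball and repeating the Fourier argument gives (3). ∎

**Lemma 7.** There is $\kappa\ge0$ such that $r^2S(rk)\to\kappa|k|^{-2}$ in $C^\infty_{\rm loc}(\mathbb R^d\setminus0)$ as $r\downarrow0$.

*Proof.* By (3) the family is precompact. Let $S_\infty\le C|k|^{-2}$ be a limit point. If $\nu$ represents $S(te_1)$, dominated convergence gives $t^2S(te_1)\to\kappa:=\nu(\{1\})$. It therefore suffices to show that $S_\infty$ is invariant under rotations of each coordinate plane.

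*Step 1: separate analyticity.* Fix a root $\alpha$ and $0\ne p\perp\alpha$. In the representation of $r^2S(rp+rt\alpha)$, the part $\lambda\le0$ contributes $O(r^2)$. The rest has the form $\int(m^2+z^2)^{-1}\nu'(dm)$, where $z=(2/r)\sin(rt/2)$ and $\nu'\ge0$. For $\operatorname{Re}z>0$ we have $|m^2+z^2|\ge(m^2+|z|^2)\cos\arg z$. By Vitali's theorem, $S_\infty(p+z\alpha)$ extends holomorphically to $\operatorname{Re}z>0$, with modulus at most $S_\infty(p+|z|\alpha)/\cos\arg z$.

*Step 2: joint analyticity.* Let $a,a'$ be orthogonal unit vectors along two roots in a coordinate plane, and let $p'$ be orthogonal to that plane. Put
$$g(u,v)=e^{u+v}S_\infty(e^ua+e^va'+p').$$
For real $v$, this is holomorphic in $|\operatorname{Im}u|<\pi/2$ and bounded by $C/\cos\operatorname{Im}u$. The same holds with $u$ and $v$ exchanged.

For real $u_0,v_0$ set $g_0=g\,e^{-(u-u_0)^2-(v-v_0)^2}$. Shifting one contour at a time and applying Plancherel's theorem gives
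$$\big\|e^{(\pi/2-\delta/2)\max(|\xi|,|\zeta|)}\,\hat g_0(\xi,\zeta)\big\|_2\le C/\delta .$$
Fourier inversion now extends $g$ holomorphically to $|\operatorname{Im}u|+|\operatorname{Im}v|<\pi/2$. Taking $(u_0,v_0)=\operatorname{Re}(u,v)$ and applying Cauchy–Schwarz yields
$$|g(u,v)|\le C\delta^{-2}\quad\text{if }|\operatorname{Im}u|+|\operatorname{Im}v|\le\pi/2-\delta.\tag{5}$$

*Step 3: Liouville's theorem.* For $R>0$, consider $h(\vartheta)=S_\infty(R\cos\vartheta\,a+R\sin\vartheta\,a'+p')$. Let $\vartheta=x+iy$ with $x\in[\pi/16,7\pi/16]$. Then
$$|\arg\cos\vartheta|+|\arg\sin\vartheta|=\arctan(\tan x\tanh|y|)+\arctan(\cot x\tanh|y|)\le\frac\pi2-ce^{-2|y|},$$
and $|\cos\vartheta\sin\vartheta|\ge ce^{2|y|}$. By (5), $h$ is holomorphic on this strip and is $O(e^{2|y|})$ there.

The coordinate frames and the diagonal frames together give all translates of this strip by multiples of $\pi/4$. These strips cover $\mathbb C$, and the extensions agree on overlaps because they agree on the real line. So $h$ is entire and $O(e^{2|y|})$. By lattice symmetry it is $\pi/2$-periodic. Shifting the contour shows that its coefficient of $e^{4in\vartheta}$ vanishes for $n\ne0$. Thus $h$ is constant. ∎

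**Proof of (a)–(c).** Part (a) follows from Lemmas 6 and 7, with $b=\mathbf S(\{\boldsymbol\pi\})$.

For (b), integrate $2(1-\cos k\cdot x)$ against $\mathbf S$. Use (a) near $0$ and (1) elsewhere.

For (c), let $P$ be a trigonometric polynomial vanishing to second order at $0$ and $\boldsymbol\pi$. Decompose $PS$ smoothly into dyadic shells about these two points. By (3) and integration by parts, a shell of radius $r$ contributes at most $Cr^d\min(1,(r|x|)^{-d-1})$ to $\int PSe^{ik\cdot x}dk$. Hence
$$\Big|\int PSe^{ik\cdot x}dk\Big|\le C(1+|x|)^{-d}.\tag{6}$$
The covariance in (c) corresponds to $P=(e^{-ik_i}-1)(e^{ik_j}-1)\prod_l\cos^2(k_l/2)$, which vanishes to order $2d\ge4$ at $\boldsymbol\pi$. Subtract from $PS$ the function $\kappa k_ik_j|k|^{-2}$ times a cutoff at $0$. The subtracted term contributes $-\kappa\partial_i\partial_jG_0(x)$, up to a rapidly decaying error. By Lemma 7, the shell bounds for the remainder gain a factor that tends to zero with $r$. So the remainder is $o(|x|^{-d})$. ∎

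## 3. The central limit theorem

### 3.1 A criterion in one direction

Fix a coordinate direction, with unit shift $\tau$ and reflection $\theta$ at level $0$. Write $\mathcal F_{[a,b]}$ for the $\sigma$-field of the slab between levels $a$ and $b$.

The form $\mathbb E[\overline{\theta F}\,G]$ on $L^2(\mathcal F_{[0,\infty)})$ defines a Hilbert space. The class $[F]$ of $F$ has norm at most $\|F\|_2$.

If $A$ is $\mathcal F_{[0,\ell]}$-measurable and $|A|\le1$, then $M_A[F]=[A\,\tau^\ell F]$ is a contraction. Indeed, its formal adjoint has the same form, so $\|(M_A^*M_A)^n[F]\|\le\|F\|_2$ for all $n$. Iterated Cauchy–Schwarz then gives $\|M_A[F]\|\le\|[F]\|$. In particular, $T[F]=[\tau F]$ is a self-adjoint contraction.

**Lemma 8.** Let $Y_N\in L^2(\mathcal F_{[0,1]})$ be real and centred, and let $\rho_N$ be the spectral measure of $[Y_N]$ for $T$. Assume the following two conditions.

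**(L)** The sequence $(\tau^tY_N)_{t\in\mathbb Z}$ converges in finite-dimensional distributions to $(Z_t)$, and $\mathbb EY_N^2\to\mathbb EZ_0^2<\infty$. The ergodic averages
$$A_\ell=\lim_{m\to\infty}\frac1{m\ell}\sum_{j<m}(Z_{j\ell}+\dots+Z_{j\ell+\ell-1})^2$$
converge in $L^1$ to a constant $v$ as $\ell\to\infty$ through even integers.

**(K)** $\displaystyle\lim_{\delta\downarrow0}\limsup_{N}\int_{(1-\delta,1]}\frac{\rho_N(d\lambda)}{1-\lambda}=0.$

Then, for any $n=n_N\to\infty$ and any $\mathcal F_{(-\infty,0]}$-measurable $G=G^{(N)}$ with $|G|\le1$,
$$\mathbb E\Big[G\exp\Big(in^{-1/2}\sum_{t=0}^{n-1}\tau^tY_N\Big)\Big]-e^{-v/2}\,\mathbb EG\longrightarrow0 .$$

*Proof.* Fix an even $\ell$, and put
$$\varepsilon=n^{-1/2},\quad J=\lfloor n/\ell\rfloor,\quad B=\sum_{t<\ell}\tau^tY_N,\quad B_j=\tau^{j\ell}B,\quad G_j=G\,e^{i\varepsilon(B_0+\dots+B_{j-1})}.$$
By (L), the variables $B^2$ are uniformly integrable in $N$. Therefore, uniformly in $j$,
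$$\mathbb EG_{j+1}-\mathbb EG_j=i\varepsilon\,\mathbb E[G_jB_j]-\tfrac12\varepsilon^2\,\mathbb E[G_jB_j^2]+o(\varepsilon^2).\tag{7}$$

*The linear term.* Put $u_j=[\theta\tau^{-j\ell}\overline{G_j}]$ and $B'=\tau^\ell\theta B$. Then $\mathbb E[G_jB_j]=\langle u_j,[B]\rangle$ and $u_{j+1}=M_{\exp(-i\varepsilon B')}u_j$. Define
$$D_j(s)=\|u_j\|^2-\|M_{\exp(-isB')}u_j\|^2\ge0 .$$
The last norm has the form $\mathbb E[Ue^{-is(B'-\theta B')}]$ with $|U|\le1$. Hence $|D_j''|\le4\|B\|_2^2$. Taking the second difference at $0,\varepsilon,2\varepsilon$ and using $D_j(2\varepsilon)\ge0$ gives
$$\langle u_j,(1-T^{2\ell})u_j\rangle=D_j(0)\le2D_j(\varepsilon)+4\varepsilon^2\|B\|_2^2 .$$
The terms $D_j(\varepsilon)=\|u_j\|^2-\|u_{j+1}\|^2$ telescope, so $\sum_{j<J}D_j(0)\le2+4\|B\|_2^2/\ell$.

We have $[B]=\sum_{t<\ell}T^t[Y_N]$. Since $\ell$ is even, Cauchy–Schwarz gives
$$\Big(\varepsilon\sum_{j<J}|\mathbb E[G_jB_j]|\Big)^2\le\Big(2+\frac{4\|B\|_2^2}{\ell}\Big)\int\frac{1-\lambda^\ell}{\ell(1-\lambda)^2(1+\lambda^\ell)}\,\rho_N(d\lambda).$$
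The integrand is at most $\min\{(1-\lambda)^{-1},\ell^{-1}(1-\lambda)^{-2}\}$, and $\|B\|_2^2/\ell\to\mathbb EA_\ell$. By (K), the right side tends to zero as $N\to\infty$ and then $\ell\to\infty$.

*The quadratic term.* Group the indices $j$ into runs of fixed length $m$. By uniform integrability, we may replace $G_j$ by its first value in each run, at a total cost $o(1)$. Letting $N\to\infty$ and then $m\to\infty$ gives
$$\limsup_N\ \max_{j\le J}\ \varepsilon^2\Big|\sum_{i<j}\mathbb E[G_i(B_i^2-\ell v)]\Big|\le\|A_\ell-v\|_1 .$$

Summing (7) now shows that
$$\mathbb EG_j=\mathbb EG-\frac{v\ell}{2n}\sum_{i<j}\mathbb EG_i+\text{error},$$
where the error tends to zero uniformly in $j\le J$ as $N\to\infty$ and then $\ell\to\infty$. The discrete Gronwall inequality finishes the proof, since the last $n-J\ell<\ell$ summands are negligible. ∎

### 3.2 Sums over lower-dimensional sublattices

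Put $\bar\varphi(x)=\frac12(\varphi(x)+\varphi(x+e_1))$ and $\bar\eta=\nabla\bar\varphi$. Let $\mathcal O$ be the real linear span of the variables $\bar\eta_i(x)$. By (3), elements of $\mathcal O$ have bounded spectral densities. By (6), for $O,O'\in\mathcal O$,
$$|\mathbb E[O\,\tau_xO']|\le C(1+|x|)^{-d}.\tag{8}$$

For $1\le m\le d-1$, identify $\mathbb Z^m$ with the span of $e_1,\dots,e_m$. For real $g\in L^2(\mathbb R^m)$ put
$$W_N^m(g,O)=\sum_{y\in\mathbb Z^m}g_N(y)\,\tau_yO,\qquad g_N(y)=N^{m/2}\int_{(y+[0,1)^m)/N}g .$$
The bound (8) is summable over $\mathbb Z^m$. Hence
$$\|W_N^m(g,O)\|_2\le C\|g_N\|_{\ell^2}\le C\|g\|_2,$$
and the covariances converge to $\langle g,g'\rangle\sum_{y\in\mathbb Z^m}\mathbb E[O\,\tau_yO']$.

**Lemma 9.** The variables $W_N^m(g,O)$ converge jointly to a centred Gaussian family with these covariances.

*Proof.* We use induction on $m$, applying Lemma 8 in direction $e_m$. By the $L^2$ bound, we may take each $g$ to be a step function in its last coordinate. Up to an error that vanishes in $L^2$, a linear combination of the variables is then
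$$N^{-1/2}\sum_I\sum_{t\in NI\cap\mathbb Z}\tau^tY_N^I,\tag{9}$$
where $I$ runs over finitely many disjoint half-open intervals. Each $Y_N^I$ is a combination of variables $W_N^{m-1}$. When $m=1$, it is a fixed element of $\mathcal O$.

Shifting an individual edge variable along $e_m$ changes (9) negligibly. When $m=1$, so does replacing $\bar\eta$ by $\eta$. We may therefore assume that $Y=Y_N^I$ is $\mathcal F_{[0,1]}$-measurable. In all cases $(1+\tau)Y$ is built from elements of $\mathcal O$.

*Condition (K).* The space $\mathcal O$ is $\theta$-invariant, so (8) gives, uniformly in $N$,
$$\|T^n(1+T)[Y]\|^2\le C\sum_{y\in\mathbb Z^{m-1}}(1+n+|y|)^{-d}\le C(1+n)^{-2}.$$
Taking $n\approx1/\delta$ gives $\rho_N([1-\delta,1])\le C\delta^2$. Summing over dyadic $\delta$ proves (K).

*Condition (L) for $m\ge2$.* By induction, $(Z_t)$ is a stationary Gaussian sequence, and by (8) its covariances are summable. It is therefore mixing. So (L) holds with $v=\sum_t\mathbb EZ_0Z_t$.

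*Condition (L) for $m=1$.* Here $Z_t=\tau^tY$, and by (8) $\mathbb EA_\ell$ converges to the asymptotic variance $v$. By Lemma 5, $A_\ell$ is invariant under even translations. Hence $A_\ell+\tau A_\ell$ is translation invariant, and equals $2\mathbb EA_\ell$. With $B=\sum_{t<\ell}\tau^tY$,
$$\|A_\ell-\tau A_\ell\|_1\le\ell^{-1}\|B^2-\tau B^2\|_1\le4\ell^{-1}\|B\|_2\|Y\|_2\to0 .$$
This proves (L).

Now apply Lemma 8 to the intervals in (9) one at a time, starting from the last. The limit is Gaussian with variance $\sum_I|I|v_I$, which is the claimed variance. ∎

### 3.3 Proof of (d)

We work in direction $e_d$ and write $k=(p,t)$. Let $g$ be a real Schwartz function on $\mathbb R^{d-1}$, with $\hat g$ compactly supported away from $0$. Put $g^N(y)=N^{-(d-1)/2}g(y/N)$. Define $h^N$ by $\hat h^N(p)=e^{-|p|}\hat g^N(p)$ on $[-\pi,\pi]^{d-1}$. For large $N$, both functions have sum zero, and their transforms are supported where $|p|\asymp1/N$. Set
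$$Y_N(g)=\sum_y\big(g^N(y)\,\bar\varphi(y,1)-h^N(y)\,\bar\varphi(y,0)\big).$$
This discretises $(\partial_d+|\nabla_y|)\varphi$, which is white noise when $\varphi$ is the GFF.

*Condition (L).* By (3), $\int S(p,t)\,dt\le C/|p|$ for small $p$. Consequently
$$Y_N(g)-W_N^{d-1}(g,\bar\eta_d(0))\to0\quad\text{in }L^2.$$
By Lemma 9, $(Z_t)$ is Gaussian. By bounded convergence, its spectral density is $\|g\|_2^2\,|e^{it}-1|^2S(0,t)$. This is bounded and tends to $\kappa\|g\|_2^2$ as $t\to0$. So (L) holds with $v=\kappa\|g\|_2^2$.

*Condition (K).* For small $p\neq0$, let $\nu_p$ represent $S(p,\cdot)\in\mathscr S$. Its mass is bounded uniformly in $p$. Since $S(p,\cdot)$ is continuous on the whole circle, $\nu_p$ has no atoms at $\pm1$, and the representation holds for all $t$. Thus
$$\int S(p,t)e^{int}dt=\int\frac{\lambda^{|n|}}{1-\lambda^2}\,\nu_p(d\lambda).$$
Computing the moments $\mathbb E[\theta Y_N\,\tau^nY_N]$ from this formula gives
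$$\rho_N(d\lambda)=\int|\hat g^N(p)|^2\cos^2(p_1/2)\,\frac{(\lambda-e^{-|p|})^2}{1-\lambda^2}\,\nu_p(d\lambda)\,dp .$$
With $q=1-e^{-|p|}$, it therefore suffices to show
$$\lim_{\delta\downarrow0}\limsup_{p\to0}\int_{\lambda>1-\delta}\Big(1-\frac q{1-\lambda}\Big)^2\nu_p(d\lambda)=0.\tag{10}$$

Expand the square. By (a), as $p\to0$,
$$q^2\!\int\frac{\nu_p(d\lambda)}{(1-\lambda)^2}=q^2S(p,0)\to\kappa,\qquad q\!\int\frac{\nu_p(d\lambda)}{1-\lambda}=q\!\int(1+\cos t)S(p,t)\,dt\to\kappa .$$
The region $\lambda\le1-\delta$ contributes $o(1)$ to both integrals. For $\lambda>1-\delta$ we have $|1-\lambda e^{it}|^2\le\delta^2+t^2$. Taking $t=\sqrt\delta$ gives
$$\limsup_{p\to0}\nu_p(\lambda>1-\delta)\le(\delta^2+\delta)\,S(0,\sqrt\delta),$$
which tends to $\kappa$ as $\delta\downarrow0$. So the left side of (10) is at most $\kappa-2\kappa+\kappa=0$.

*Conclusion.* Let $F(y,s)=\sum_Ig_I(y)\mathbf 1_I(s)$, with finitely many disjoint intervals $I$ and with each $g_I$ as above. Such functions are dense in real $L^2(\mathbb R^d)$. By Lemma 8,
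$$\xi_N(F):=N^{-1/2}\sum_I\sum_{s\in NI\cap\mathbb Z}\tau^sY_N(g_I)\ \Longrightarrow\ \mathcal N(0,\kappa\|F\|_2^2).$$

Given $u$, define the real function $F_u\in L^2$ by $\hat F_u=ik\cdot\hat u/(it+|p|)$. Then $\|F_u\|_2^2=\int|k\cdot\hat u|^2|k|^{-2}dk$. Substitute $k\to k/N$ in (1). The rescaled discrete transforms of $u$ and $F$ converge in $L^2$, and by (a) the multipliers converge boundedly away from $\boldsymbol\pi$. Near $\boldsymbol\pi$, the transform of $u$ is smaller than any power of $1/N$, and the multiplier for $\bar\varphi$ is bounded. Therefore
$$\|\eta_N(u)-\xi_N(F)\|_2^2\to\kappa\int\frac{|ik\cdot\hat u-(it+|p|)\hat F|^2}{|k|^2}\,dk=\kappa\|F_u-F\|_2^2 .$$
Taking $F=0$ gives convergence of the variance. Letting $F\to F_u$ gives convergence in law. This completes the proof of Theorem 2. ∎

## 4. Fully reflection positive minimisers

### 4.1 Free energy

Let $M=\max(1,\sup w)$. For a finite connected set $A$, let $Q_A$ be the measure $\prod_{e\subset A}w(\eta_e)\,d\varphi$ on heights modulo constants. Put
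$$I_A(\nu)=\operatorname{Ent}(\nu|_{\mathcal F_A}\mid Q_A),\qquad \operatorname{Ent}(\nu\mid Q)=\int\log\frac{d\nu}{dQ}\,d\nu .$$
For a finite set $D$ with outside heights $\xi$, define $Q_D^\xi$ in the same way, using all edges that meet $D$. Let $Z_D^\xi$ be its mass. A gradient measure is *Gibbs* if, for every finite $D$, its conditional law in $D$ given $\mathcal F_{D^c}$ is $Q_D^\xi/Z_D^\xi$.

Let $Q$ be any of these measures, or the analogous measure on a torus. Let $A_i$ be disjoint connected subsets of its domain, and let $E$ be the number of its edges lying in no $A_i$. Then
$$\operatorname{Ent}(\nu\mid Q)\ge\sum_iI_{A_i}(\nu)-E\log M.\tag{11}$$
To see this, extend spanning trees of the $A_i$ to a spanning tree of the domain, with any boundary wired. Use the gradients on this tree as coordinates, and bound the weights of all remaining edges outside the $A_i$ by $M$. Then $Q$ is at most $M^E$ times a product of the $Q_{A_i}$ and copies of $w\,ds$. Superadditivity of relative entropy gives (11). The argument also allows edges outside the $A_i$ and the tree to carry $\sqrt w$ in place of $w$.

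Let $\Lambda_n$ be a cube of side $n$. For translation-invariant $\nu$, (11) shows that the specific free energy exists:
$$\mathfrak f(\nu)=\lim_nn^{-d}I_{\Lambda_n}(\nu)=\sup_n\Big(n^{-d}I_{\Lambda_n}(\nu)-\frac{d\log M}n\Big).$$
It is affine, because $I_{\Lambda_n}$ is convex, and is concave up to an error $\log2$.

We use the topology of convergence on bounded measurable local functions. In it $\mathfrak f$ is lower semicontinuous. Its sublevel sets are compact and metrisable, because bounded entropy makes the densities uniformly integrable.

The next fact follows from (11), averaged over all positions of a grid of cubes, together with convexity of entropy.

**Averaging principle.** Let $D_n$ be growing tori, or the lattice points in dilates of a convex body. Let $\nu_n$ be a mixture of laws on $D_n$, possibly with varying boundary conditions. Suppose their mean entropy relative to the corresponding measures $Q$ is at most $(a+o(1))|D_n|$. Then the translation averages of $\nu_n$ have a subsequential limit $\nu$, which is translation invariant and satisfies $\mathfrak f(\nu)\le a$.

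Choose a continuity point $s_0$ of $w$ with $w(s_0)>0$. Keeping the even heights near $0$ and the odd heights near $s_0$ shows that the partition function of an even torus $\mathbb T$ is at least $c_1^{|\mathbb T|}$, with $c_1>0$. So $\mathfrak f_*=\min\mathfrak f$ is finite and attained. The averaging principle also gives the upper bound in
$$c_1^{|\mathbb T|}\le Z_{\mathbb T}\le e^{-\mathfrak f_*|\mathbb T|+o(|\mathbb T|)}.\tag{12}$$

**Lemma 10.** Every minimiser $\mu$ is Gibbs. Along dilates $D$ of a convex body,
$$-\mathbb E\log Z_D^\xi\le\mathfrak f_*|D|+o(|D|).\tag{13}$$

*Proof.* Suppose the Gibbs property fails for a cube $D$. Then, for some larger cube $\Lambda_m$ surrounding $D$, the conditional law in $D$ given $\mathcal F_{\Lambda_m\setminus D}$ has mean entropy $c>0$ relative to the Gibbs kernel. Tile $\Lambda_n$ by copies of $\Lambda_m$, and resample every copy of $D$ from the Gibbs kernel. By the chain rule, superadditivity and convexity, this lowers $I_{\Lambda_n}$ by at least $c$ per tile. The averaging principle then contradicts minimality.

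For (13), take a cube $\Lambda$ surrounding $D$, of comparable volume. The Gibbs property gives $I_\Lambda(\mu)=I_{\Lambda\setminus D}(\mu)-\mathbb E\log Z_D^\xi$. By (11), $I_{\Lambda\setminus D}(\mu)\ge\mathfrak f_*|\Lambda\setminus D|-o(|\Lambda|)$. ∎

### 4.2 Folding

Let $\mu$ be a minimiser and $H$ a wall. Put
$$\mathcal W_H=\bigcap_{\Lambda\text{ finite}}\mathcal F_{H\cup\Lambda^c}.$$
By the Gibbs property and backward martingale convergence, the two sides of $H$ are conditionally independent given $\mathcal W_H$.

Define $\mu_H^+$ as follows: given $\mathcal W_H$, take two independent samples of the side $H^+$, and reflect one of them onto $H^-$. Define $\mu_H^-$ similarly, using $H^-$. Put
$$\Delta_H=\mu_H^++\mu_H^--\mu-\theta\mu,\qquad \delta_H(F)=\mathbb E[F-\theta F\mid\mathcal W_H].$$
Expanding the four terms gives, for bounded $\mathcal F_{H^+}$-measurable $F$ and $G$,
$$\Delta_H(F\,\theta G)=\mathbb E[\delta_H(F)\,\delta_H(G)].\tag{14}$$

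In particular, $\Delta_H$ vanishes on functions supported on one side of $H$. If $\Delta_H=0$, then $\delta_H=0$ on these functions, and
$$\mu(F\,\theta G)=\mathbb E\big[\mathbb E(F\mid\mathcal W_H)\,\mathbb E(G\mid\mathcal W_H)\big].$$
Hence $\mu$ is FRP as soon as $\Delta_H=0$ for every wall.

**Lemma 11 (folding).** Let $\mu$ be a minimiser, $\alpha$ a root, and $\ell$ a positive even integer. There is a minimiser $\nu$ such that
$$\nu=\tfrac12(\mu+\theta\mu)+\frac1{2\ell}\sum_{H\perp\alpha}\Delta_H\quad\text{on }\mathcal F_B\tag{15}$$
for every finite connected $B$ on which $\alpha\cdot x$ varies by less than $\ell$. Here $\theta$ is the reflection in any wall normal to $\alpha$.

*Proof. Step 1: a Markov chain of slabs.* Call $\alpha\cdot x$ the level of $x$. For even $n$, let $D$ consist of the sites within distance $n$ of $\mathbb R\alpha$ whose level lies in $[0,n\ell]$. Since $\ell$ is even, the $n$ slabs between consecutive levels $j\ell$ are lattice translates of one another. Condition $\mu$ on the heights $\xi$ outside $D$. Let $X_j$ be the heights in $D$ at level $j\ell$.

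Let $K_j$ be the product of the weights of the edges that meet $D$ and lie in the closed slab $[j\ell,(j+1)\ell]$. In this product, an edge within one of the two bounding walls receives $\sqrt w$. Then $Q_D^\xi$ has density
$$a_0(X_0)\,K_0\cdots K_{n-1}\,b_n(X_n)$$
for suitable end factors $a_0$ and $b_n$. Let $a_j$ and $b_j$ be the integrals of the factors below and above level $j\ell$. Then $X_j$ has density $p_j=a_jb_j/Z$, where $Z=Z_D^\xi$.

Every site has an edge of full weight to the level below, and one to the level above. Keep one such edge per site and bound the other weights by $M$. This shows that $a_j$ and $b_j$ are bounded and integrable, and that
$$\int a_0^2\le e^{Cn^{d-1}},\qquad \int b_n^2\le e^{Cn^{d-1}}.$$
Since $s(\log s)^-\le1$, the numbers $r_j=\int p_j\log(b_j/a_j)$ are finite. By Jensen's inequality,
$$r_0=\log Z+\int p_0\log\frac{p_0}{a_0^2}\ge\log Z-Cn^{d-1}.$$
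In the same way, $r_n\le-\log Z+Cn^{d-1}$.

*Step 2: the folded measure.* Choose $j\in\{0,\dots,n-1\}$ uniformly and sample slab $j$. Given its upper wall, sample an independent copy of that slab and place its mirror image on top. Given the new top wall, which is a copy of $X_j$, sample slab $j$ again. Continue until there are $n$ slabs, reflecting the lateral boundary heights in the same way.

Each slab has the law of slab $j$ or of its mirror image. The two transition densities are
$$K_j\,\frac{b_{j+1}(X_{j+1})}{b_j(X_j)}\qquad\text{and}\qquad K_j\,\frac{a_j(X_j)}{a_{j+1}(X_{j+1})}.$$
The product of the $n$ copies of $K_j$ is the Gibbs weight of the stack, except that the end walls carry $\sqrt w$. Given the bottom wall, the mean entropy of the stack relative to this weight is exactly $\frac n2(r_{j+1}-r_j)$.

The average over $j$ telescopes. Averaging also over $\xi$ and using (13), the mean entropy is
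$$\tfrac12\,\mathbb E(r_n-r_0)\le-\mathbb E\log Z+Cn^{d-1}\le\mathfrak f_*|D|+o(|D|).$$
The averaging principle yields a minimiser $\nu$.

*Step 3: local statistics.* Let $\Psi$ be a product of bounded functions of the edge gradients in $B$. Such products determine measures on $\mathcal F_B$.

A translate of $\Psi$ lying within one slab has expectation $\mu(\Psi)$ or $\theta\mu(\Psi)$. A translate cut by a fold has its expectation under one of the two doubled measures, with $\mathcal W_H$ replaced by $\mathcal F_{H\cup D^c}$. By backward martingale convergence, this replacement has a vanishing effect far from the boundary of $D$. That covers all but a vanishing fraction of the positions and of the indices $j$.

Suppose that $s$ walls normal to $\alpha$ cut $B$. Among the $2\ell$ levels in one period, $\ell-s$ give $\mu$ and $\ell-s$ give $\theta\mu$. Each cutting wall gives $\mu_H^+$ once and $\mu_H^-$ once. This is (15). ∎

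### 4.3 Removing the defects

For a finite set $B\subset\mathbb Z^d$, let $c(B)$ and $r(B)$ be the centre and radius of its smallest enclosing Euclidean ball. Call $B$ a *lattice ball* if it contains every lattice point of that ball. Every finite set lies in a lattice ball of the same radius. Lattice balls are connected, since one may move each coordinate towards an integer nearest to that of the centre.

Let $J>0$ be the Green function of $1-\Delta$ on $\mathbb R^d$. For a lattice ball $B$ put
$$\Psi_B=\exp\Big(-\sum_{\{x,y\}\subset B,\ x\ne y}J(x-y)\,(\varphi(x)-\varphi(y))^2\Big).$$

**Lemma 12.** If $c(B)\in H$, then $\Delta_H(\Psi_B)\ge0$. Equality implies that $\Delta_H=0$ on $\mathcal F_B$.

*Proof.* We have $\theta B=B$, and we may assume $B\not\subset H$. Measure heights from a site of $B\cap H$. For $x,y\in B\cap H^+\setminus H$, put
$$\varphi^+_x=\varphi(x),\qquad \varphi^-_x=\varphi(\theta x),\qquad K_{xy}=J(x-\theta y).$$
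Write $x=(x',t_x)$, where $t_x>0$ is the distance to $H$, and let $\omega=(1+|p|^2)^{1/2}$. Then
$$\sum_{x,y}a_xa_yK_{xy}=\int_{\mathbb R^{d-1}}\Big|\sum_xa_xe^{ip\cdot x'-t_x\omega}\Big|^2\frac{dp}{2\omega}.$$
The functions of $p$ in this sum are linearly independent, as one sees by letting $|p|\to\infty$. So $K$ is positive definite.

The only terms of $\log\Psi_B$ that couple $\varphi^+$ to $\varphi^-$ sum to $2\varphi^+\cdot K\varphi^-$. Hence
$$\Psi_B=A\cdot\theta A\cdot e^{-(\varphi^+-\varphi^-)\cdot K(\varphi^+-\varphi^-)},$$
with $A>0$ and $\mathcal F_{B\cap H^+}$-measurable. Setting $\varphi^-=\varphi^+$ shows that $A\le1$. The last factor is the Fourier transform of a non-degenerate Gaussian measure $\gamma$. By (14),
$$\Delta_H(\Psi_B)=\int\mathbb E\big|\delta_H(Ae^{i\zeta\cdot\varphi^+})\big|^2\,\gamma(d\zeta)\ge0 .$$

Suppose this vanishes. The heights on $B\cap H$ are $\mathcal W_H$-measurable, and $A>0$. By uniqueness of Fourier transforms, $\varphi^+$ and $\varphi^-$ have the same conditional law given $\mathcal W_H$. Then (14) gives $\Delta_H=0$ on $\mathcal F_B$. ∎

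**Proof of Theorem 3(2).** Up to translation, there are finitely many lattice balls of bounded radius. List the radii as $0=R_0<R_1<\cdots$.

Let $\mathcal E_0$ be the set of minimisers invariant under all lattice automorphisms. It is compact, and it is non-empty because $\mathfrak f$ is affine. Put
$$L_n(\mu)=\sum_B\mu(\Psi_B),$$
summed over the lattice balls of radius $R_n$ modulo translation. Let $\mathcal E_n$ be the set of maximisers of $L_n$ in $\mathcal E_{n-1}$. These sets are non-empty, compact and nested. We prove the following claim by induction.

> If $\mu\in\mathcal E_n$, then $\Delta_H=0$ on $\mathcal F_B$ for every wall $H$ and every finite $B$ with $r(B)\le R_n$.

The case $n=0$ is trivial. Let $\mu\in\mathcal E_n$ with $n\ge1$, and let $B$ be a lattice ball of radius $R_n$.

*Walls that miss the centre.* Suppose $c(B)$ lies in $H^-$, at distance $s>0$ from $H$. Then $B\cap H^+$ and its mirror image lie in a ball of radius $(R_n^2-s^2)^{1/2}<R_n$, or are empty. By induction,
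$$\mathbb E\,\delta_H(F)^2=\Delta_H(F\,\theta F)=0$$
for every bounded real $\mathcal F_{B\cap H^+}$-measurable $F$. By (14), $\Delta_H=0$ on $\mathcal F_B$.

*Walls through the centre.* Apply Lemma 11 with $\ell$ large, and average over all roots and over the lattice point group. This gives $\mu'\in\mathcal E_0$ and $c>0$ such that
$$\mu'=\mu+c\sum_H\Delta_H$$
on all lattice balls of radius at most $R_n$. The sum is over all walls.

By induction, $L_j(\mu')=L_j(\mu)$ for $j<n$, so $\mu'\in\mathcal E_{n-1}$. Maximality of $L_n(\mu)$ gives
$$\sum_B\sum_H\Delta_H(\Psi_B)\le0 .$$
The terms with $c(B)\notin H$ vanish, and the others are non-negative by Lemma 12. So all terms vanish, and Lemma 12 completes the induction.

Every measure in $\bigcap_n\mathcal E_n$ is therefore FRP. The FRP minimisers form a compact convex set; let $\mu$ be an extreme point. Suppose $A$ is a translation-invariant event with $0<\mu(A)<1$. By Lemma 5, both $\mu(\cdot\mid A)$ and $\mu(\cdot\mid A^c)$ are FRP. Both are minimisers, because $\mathfrak f$ is affine. This contradicts extremality, so $\mu$ is ergodic. ∎

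**Proof of Theorem 3(4).** Suppose a minimiser $\mu$ is not FRP. By (14), there are a wall $H$ and a local function $\Psi=F\,\theta F$ with $\Delta_H(\Psi)>0$. Let $\alpha$ be a root normal to $H$.

In the proof of Lemma 11, average only over translations whose level lies in $2\ell\mathbb Z$. These averages are dominated by a constant multiple of the full ones. A subsequential limit therefore exists, and it is a periodic minimiser.

Under this limit, consider the expectation of the translate of $\Psi$ centred at level $t$. It equals $\mu(\Psi)$ unless $t$ is within a fixed distance of $\ell\mathbb Z$. Its values at $t=0$ and $t=\ell$ sum to $2\mu(\Psi)+\Delta_H(\Psi)$. So it is not constant in $t$, and its period is at least $\ell-C$. Since $\ell$ is arbitrarily large, the claim follows. ∎

## 5. Moments and non-degeneracy

**Lemma 13.** There are $C,c>0$, depending only on $d$ and $w$, with the following property. For every minimiser $\mu$, every even measurable $\psi$ with values in $[0,1]$, and every finite edge set $A$,
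$$\mu\Big(\prod_{e\in A}\psi(\eta_e)\Big)\le2z^{|A|},\qquad z=C\Big(\int\psi w\Big)^c .$$

*Proof.* Write $\Psi$ for the product.

*Step 1: the torus.* The Gibbs measure on $\mathbb T=(\mathbb Z/2n\mathbb Z)^d$ is reflection positive in coordinate planes through sites. So the chessboard estimate [FILS] applies; see [BK2, MiP] for gradient fields. It states that
$$\mathbb E_{\mathbb T}\prod_xF_x\le\prod_x\big(\mathbb E_{\mathbb T}F_x^{\rm per}\big)^{1/|\mathbb T|}.$$
Here $F_x\ge0$ depends on the unit cube at $x$, and $F_x^{\rm per}$ is the product of its successive reflections into all unit cubes.

For $F_x=\psi(\eta_e)$, this product involves $2^{1-d}|\mathbb T|$ parallel edges. At least half of them fit in one spanning tree. By (12), the corresponding factor is at most $M^dc_1^{-1}(\int\psi w)^{2^{-d}}$. Keep only the edges of $A$ in the most frequent direction. This gives $\mathbb E_{\mathbb T}\Psi\le z^{|A|}$ for every edge set $A$ in $\mathbb T$, with suitable $C$ and $c$.

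*Step 2: transfer to $\mu$.* Place $k\asymp n^d$ disjoint translates of $A$ in the interior of $\Lambda=\{0,\dots,n\}^d$. Let $\Psi_j$ be the corresponding translates of $\Psi$, and put $\Phi=\prod_j(1+\Psi_j)$.

The entropy inequality and (W) give $\mathbb E\log(1+|\eta_e|)<\infty$. So there is $R=e^{o(n^d)}$ such that the event $\mathcal G=\{\max_\Lambda|\varphi-\varphi(0)|\le R\}$ has probability tending to one. Conditioning on $\mathcal G$ increases $I_\Lambda(\mu)$ by at most $o(n^d)$. Jensen's inequality under $\mu(\cdot\mid\mathcal G)$, together with $\log(1+\Psi)\ge\Psi\log2$, gives
$$\log\int_{\mathcal G}\Phi\,dQ_\Lambda\ge k\,\mu(\Psi)\log2-\mathfrak f_*n^d-o(n^d).$$

This integral is at most the unpinned integral over all heights in $[-R-1,R+1]$. Double $\Lambda$ across a pair of opposite faces, reflecting $\Phi$ as well. By Cauchy–Schwarz, the square of the integral is at most the integral for the doubled graph times the partition function of the two faces. That partition function is at most $(2R+3)^2M^{O(n^{d-1})}=e^{o(n^d)}$.

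After doubling in all $d$ directions we reach $\mathbb T$. Expanding the product of the factors $1+\Psi_j$ and using Step 1 gives
$$\Big(\int_{\mathcal G}\Phi\,dQ_\Lambda\Big)^{2^d}\le e^{o(n^d)}\,Z_{\mathbb T}\,(1+z^{|A|})^{2^dk}.$$
By (12), the two estimates imply $\mu(\Psi)\log2\le\log(1+z^{|A|})\le z^{|A|}$. ∎

**Proof of Theorem 3(1).** The Gibbs property is Lemma 10. For the moments, apply Lemma 13 to a single edge with $\psi=\mathbf 1_{\{|s|>r\}}$, and use (W). ∎

**Proof of Theorem 3(3).** Since $w$ is continuous almost everywhere, it equals its lower semicontinuous envelope almost everywhere. So there is an even $\chi\in C_c^\infty(\mathbb R)$ such that $\chi^2\le w$, $w$ is bounded away from zero on $\operatorname{supp}\chi$, and $\int(w-\chi^2)$ is as small as we like.

Given $\eta$, declare each edge $e$ *rigid* independently with probability $\psi(\eta_e)$, where $\psi=1-\chi^2/w$. By Lemma 13 and the counting of connected edge sets, we can choose $\chi$ so that the size of the rigid cluster $C_x$ of a site has an exponential tail.

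Fix $0\neq U\in C_c^\infty(\mathbb R^d)$ and put $U_N(x)=N^{1-d/2}U(x/N)$. Let $v(x)$ be the value of $U_N$ at the lexicographically first site of $C_x$. Then $v$ is finitely supported and constant on rigid clusters. Let $X=\eta_N(\nabla U)$, and write $X(v)$ for the value of this linear functional at $\varphi=v$.

Condition on the set of rigid edges and on $\varphi$ modulo $\mathbb Rv$. If $v\ne0$, the Gibbs property gives $\varphi=\varphi^0+sv$, where $s$ has density proportional to $a(s)^2$, with
$$a(s)=\prod_{e:\,\nabla_ev\ne0}\chi(\nabla_e\varphi^0+s\nabla_ev).$$
Since $a\in C_c^\infty$, the Fisher information $\mathcal I$ of this density is the conditional mean of $-(\log a^2)''$. Put $\mathcal I=0$ if $v=0$. The Cramér–Rao inequality gives $X(v)^2\le\mathcal I\,\mathbb E[X^2\mid\cdot\,]$. By Cauchy–Schwarz,
$$(\mathbb EX(v))^2\le\mathbb EX^2\cdot\mathbb E\mathcal I.\tag{16}$$

Let $v^e$ be $v$ recomputed with $e$ declared non-rigid. Given $\eta$, the edge $e$ is non-rigid with probability $\chi^2/w$, independently of $v^e$. The function $(\chi^2/w)\,|(\log\chi^2)''|$ is bounded. Therefore
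$$\mathbb E\mathcal I\le C\sum_e\mathbb E(\nabla_ev^e)^2 .$$
For $e=\{x,y\}$ we have $|\nabla_ev^e|\le CN^{-d/2}(|C_x|+|C_y|)$. This gradient vanishes unless $C_x\cup C_y$ meets $\operatorname{supp}U_N$. The exponential tails give $\mathbb E\mathcal I\le C$, uniformly in $N$.

Summation by parts writes $X$ as a sum of $O(N^d)$ heights with coefficients $O(N^{-d/2-1})$. Also $\mathbb E|v(x)-U_N(x)|\le CN^{-d/2}$. Hence
$$\mathbb EX(v)=X(U_N)+O(1/N)\to\int|\nabla U|^2 .$$
By (d), $\mathbb EX^2\to\kappa\int|\nabla U|^2$. So (16) forces $\kappa>0$. ∎

## 6. Proofs of Theorem 1 and Corollary 4

For Theorem 1, take an ergodic FRP minimiser from Theorem 3 and apply Theorem 2. Its tilt is zero by reflection invariance.

For Corollary 4, let $d\ge3$. Then $\mathbf S$ is a finite measure, so
$$h(x)=\lim_{n\to\infty}\Big(\varphi(x)-n^{-d}\sum_{y\in\Lambda_n}\varphi(y)\Big)$$
exists in $L^2$. The field $h$ is a stationary function of $\eta$, and $\nabla h=\eta$. Omitting finitely many sites from the averages does not change the limit. So the values of $h$ outside a finite set $D$ generate $\mathcal F_{D^c}$, and $h$ satisfies the Gibbs equations for heights. For integer heights, $h$ modulo $1$ is translation invariant and hence constant. Subtracting this constant makes $h$ integer-valued.

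Finally, take $w=\frac12\mathbf 1_{\{\pm1\}}$ on $\mathbb Z$. Proper 3-colourings of a box correspond three-to-one to gradient fields with values $\pm1$, and minimising $\mathfrak f$ means maximising entropy. So the colourings $h+a\bmod3$, for $a=0,1,2$, have ergodic laws of maximal entropy. A colouring determines $\eta$, hence $h$, hence $a$. The three laws are therefore mutually singular. ∎
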